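\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Ab}{\mathbf A}
\newcommand{\Fb}{\mathbf F}
\newcommand{\pb}{\mathbf p}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Vortices up to the second critical field]{Vortices in the Ginzburg-Landau model\\ up to the second critical field}
\author{Claude}
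\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the distribution of vortices for minimizers, and more generally for stable critical points, of the Ginzburg-Landau functional in two and three dimensions. The applied field is smooth and may vanish, and the Ginzburg-Landau parameter $\kappa$ is large. In the region where the applied field is below the second critical field, the zeros of the order parameter, counted with their degrees, match the magnetic flux up to an error of surface order, and each ball of radius $1/\kappa$ contains a bounded amount of vorticity. For a constant field of intensity $H$, this gives the vortex density in the whole range $1\ll H\leq\kappa-C/\kappa$. It was previously known only as $H/\kappa\to0$. We also prove matching upper and lower bounds on the superconducting density, which locate the second critical field up to $O(1/\kappa)$.
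\end{abstract}

\maketitle

\section{Introduction}

Let $n\in\{2,3\}$ and let $\Omega\subset\R^n$ be a smooth, bounded, simply connected domain. We consider the Ginzburg-Landau energy
\begin{equation}\label{eq:GLf}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\Big)dx+(\kappa H)^2\int_{\Omega_*}|\curl\Ab-B_0|^2\,dx\,,
\end{equation}
where $\Omega_*=\Omega$ if $n=2$ and $\Omega_*=\R^3$ if $n=3$. Here $\kappa>0$ is the Ginzburg-Landau parameter. The applied field has intensity $H>0$ and profile $B_0=\curl\Fb$, with $\Fb\in C^\infty(\R^n;\R^n)$ fixed. The order parameter $\psi$ belongs to $H^1(\Omega;\C)$. We work in the Coulomb gauge: $\Ab-\Fb$ is divergence free, lies in $H^1(\Omega)$ and is tangent to $\partial\Omega$ if $n=2$, and lies in $\dot H^1(\R^3)$ if $n=3$. A critical point is called \emph{stable} if
\[
\frac{d^2}{dt^2}\mathcal E(\psi+t\phi,\Ab)\Big|_{t=0}\geq0\quad\text{for all }\phi\in C_c^\infty(\Omega;\C)\,.
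\]
Global and local minimizers are stable.

Abrikosov \cite{Ab} predicted that, in a constant field between the first critical field and $H_{c_2}\sim\kappa$, the sample is filled with vortices, one for each quantum of flux. For two dimensional minimizers, the corresponding density $\kappa H/2\pi$ was established by Sandier-Serfaty when $\kappa^{-1}\ln\kappa\ll H\ll\kappa$ \cite{SS00,SS-b}. Attar \cite{Att} treated variable fields, again for $H\ll\kappa$. Three dimensional results at low fields can be found in \cite{BJOS,RSS}.

When $H=b\kappa$ with $b\in(0,1)$, the vortex cores are as large as the distance between them, and the usual methods for detecting vortices fail. The energy is known \cite{SS03}, but the distribution of vortices is stated as an open question in \cite{HK2}. The closest result is due to Correggi-Kachmar \cite{CK}. For $n=2$ and small $b$, they construct vortex balls of positive degree and obtain their density up to a relative error which tends to zero only as $b\to0$. For $b\to1$, the works \cite{Al06,AS,FK,Ka,KN} relate minimizers to a model in the lowest Landau level; see \cite{DS} for recent progress on that model. For a field vanishing along a curve and $H\gg\kappa$, Helffer-Kachmar \cite{HK1} showed that the energy concentrates in a thin layer around the curve. Across this layer the local field takes every value between $0$ and $H_{c_2}$, so the same difficulty arises.

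We treat all these situations at once. Let $d(x)=\dist(x,\partial\Omega)$ and
\begin{equation}\label{eq:param}
b(x)=\frac H\kappa|B_0(x)|\,,\qquad \gamma=\frac{\kappa+H}{\kappa^2}\|\nabla B_0\|_{L^\infty(\Omega)}\,,\qquad \eps(x)=\frac1{\kappa^2d(x)^2}+\gamma^{2/3}\,.
\end{equation}
Given a constant $M$, the \emph{mixed region} is
\[
\M=\{x\in\Omega~:~b(x)<1-M\eps(x)\}\,.
\]
Note that $\eps\to0$ on compact subsets of $\Omega$ as $\kappa\to\infty$, provided that $H\ll\kappa^2$. On any open set where $\psi\neq0$ a.e. and $\psi/|\psi|\in W^{1,1}$, we define the gauge invariant \emph{vorticity}
\begin{equation}\label{eq:mu}
\mu=\frac1{2\pi}\curl\Big(\im\frac{\nabla\psi}\psi\Big)\,.
\end{equation}
It is supported in the zero set of $\psi$. If $n=2$ and the zeros $x_i$ are isolated, then $\mu=\sum_i\deg(\psi,x_i)\,\delta_{x_i}$.

The following conventions are in force.
\begin{itemize}
\item $\B(x,r)$ is the open ball of center $x$ and radius $r$, and $\B_r=\B(0,r)$.
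\item $P_\kappa(\omega)=\kappa\,|\{x\in\R^n:\dist(x,\partial\omega)<1/\kappa\}|$ is the perimeter of $\omega$ at scale $1/\kappa$. It stays bounded for a fixed bounded Lipschitz set $\omega$.
\item Unless otherwise indicated, constants depend only on $\Omega$ and $B_0$.
\end{itemize}

Our principal result is the following.

\begin{thm}\label{thm:main}
There exist positive constants $M$, $C$ and $\kappa_0$ with the following property. Let $\kappa\geq\kappa_0$, $H>0$, and let $(\psi,\Ab)$ be a stable critical point of \eqref{eq:GLf}.
\begin{enumerate}
\item {\rm\bf Structure of the vortices.} For every $x\in\M$, we have $\psi/|\psi|\in W^{1,1}(\B(x,2/\kappa))$, and $\mu$ is a measure in this ball, with
\[
|\mu|\big(\B(x,2/\kappa)\big)\leq C\kappa^{2-n}\,.
\]
If $n=2$, the ball contains at most $C$ zeros of $\psi$. If $n=3$, $\mu$ is a rectifiable $1$-current with integer multiplicity there.
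\item {\rm\bf Distribution of the vortices.} For every Borel set $\omega\subset\M$,
\begin{equation}\label{eq:law}
\Big|\mu(\omega)-\frac{\kappa H}{2\pi}\int_\omega B_0\,dx\Big|\leq C\kappa\,P_\kappa(\omega)\,.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
If $n=2$, $B_0=1$ and $H=b\kappa$ with any fixed $b\in(0,1)$, then $\M$ is $\Omega$ minus a boundary layer of width $O(1/\kappa)$. The zeros in $\M$ satisfy
\[
\sum_i\deg(\psi,x_i)=\frac{b\kappa^2}{2\pi}|\Omega|+O(\kappa)\,,
\]
and every disc of radius $R/\kappa$ in $\M$, with $R\geq1$, carries the degree $bR^2/2+O(R)$.
\end{rem}

\begin{rem}
For a fixed set $\omega$, the error in \eqref{eq:law} is $o(\kappa H)$ as soon as $H\gg1$. For stable solutions this restriction is needed, since vortex-free local minimizers persist up to fields of order one \cite{BCM}.
\end{rem}

\begin{rem}
The count in \eqref{eq:law} is algebraic. The number of zeros is bounded by assertion (1), but we do not prove that all degrees equal the sign of $B_0$, nor that the vortices form a triangular lattice. Corollary~\ref{cor:match} gives a weaker comparison with the lattice.
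\end{rem}

The proof rests on the following description of the density.

\begin{thm}\label{thm:dens}
There exist positive constants $M$, $C$ and $\kappa_0$ such that, for $\kappa\geq\kappa_0$, $H>0$ and $x\in\Omega$, every critical point $(\psi,\Ab)$ of \eqref{eq:GLf} satisfies:
\begin{enumerate}
\item {\rm\bf Upper bound.} If $b(x)\leq2$, then $|\psi(x)|^2\leq C\big((1-b(x))_++\eps(x)\big)$.
\item {\rm\bf Exponential decay.} If $n=2$, $B_0=1$ and $1+M\eps(x)\leq H/\kappa\leq2$, then $|\psi(x)|\leq Ce^{-\kappa d(x)/C}$.
\item {\rm\bf Lower bound.} If $(\psi,\Ab)$ is stable and $x\in\M$, then
\[
\kappa^n\int_{\B(x,1/\kappa)}|\psi|^2\geq C^{-1}\big(1-b(x)\big)\,.
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $n=2$ and a constant field, bounds of the form (1) were obtained in \cite{FH10,FK}, at a larger distance from $H_{c_2}$. The three dimensional bound was left open in \cite{KN}.
\end{rem}

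We use neither energy asymptotics nor vortex balls. After a blow-up at scale $1/\kappa$ and division by $\sqrt{1-b}$, the order parameter converges to a real analytic function $v$. Stability forces the set $\{v\neq0\}$ to be non-empty and connected. This implies that $\re v$ and $\im v$ have no common factor, which bounds the zero sets of all nearby smooth functions. The phase gradient is bounded in $L^1$ in the same way, and \eqref{eq:law} follows by integration by parts.

Two ideas are borrowed. Changing the phase in one nodal domain goes back to Elliott-Matano-Tang \cite{EMT}, who showed that zeros of planar minimizers are isolated for fixed parameters. Controlling zero sets through complex multiplicities and slicing comes from the study of critical sets of elliptic equations \cite{HHL,HHHN}.

\section{Critical fields}

We draw here some consequences of the two theorems.

\subsection{The constant field case}
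It is pointed out in \cite[Sec.~2]{HK1} that $H_{c_2}$ has no precise definition. The surface energy already overtakes the bulk energy when $\kappa-H$ is of order $\sqrt\kappa$ \cite{FK}. Above $H=\kappa$, Agmon estimates give a decay rate of order $\sqrt{\kappa(H-\kappa)}$, which degenerates at the transition \cite{Al04,FH-b}. The next statement shows that the interior transition takes place at $\kappa+O(1/\kappa)$.

\begin{corol}
Suppose that $B_0$ is constant with $|B_0|=1$, and let $\omega\Subset\Omega$ be a Lipschitz open set. There is $C_\omega>0$ such that, for $\kappa\geq\kappa_0$:
\begin{enumerate}
\item If $H\leq\kappa-C_\omega/\kappa$, every stable critical point satisfies
\[
C_\omega^{-1}\Big(1-\frac H\kappa\Big)\leq\kappa^n\int_{\B(x,1/\kappa)}|\psi|^2\leq C_\omega\Big(1-\frac H\kappa\Big)\quad(x\in\omega)\,,\qquad
\Big|\mu(\omega)-\frac{\kappa H}{2\pi}|\omega|B_0\Big|\leq C_\omega\kappa\,.
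\]
\item If $\kappa+C_\omega/\kappa\leq H\leq2\kappa$, every critical point satisfies, in $\omega$, $|\psi|\leq C_\omega e^{-\kappa/C_\omega}$ when $n=2$ and $|\psi|\leq C_\omega/\kappa$ when $n=3$.
\end{enumerate}
\end{corol}
\begin{proof}
Here $\gamma=0$, so $\eps=O(\kappa^{-2})$ near $\omega$. Apply Theorems~\ref{thm:main} and~\ref{thm:dens}.
\end{proof}

In two dimensions, the vortices are a bounded displacement of the Abrikosov lattice, up to neutral pairs.

\begin{corol}\label{cor:match}
Let $n=2$, $B_0=1$, $\kappa\geq\kappa_0$ and $0<b_0\leq H/\kappa<1$. Let $\mathcal L$ be a triangular lattice of density $\kappa H/2\pi$. For a stable critical point, let $X_+$ and $X_-$ be the zeros in $\M$ of positive and negative degree, each repeated $|\deg|$ times. There is a matching between $X_+$ and $Y=X_-\sqcup\mathcal L$ in which matched points are at distance at most $C/\kappa$, and every point at distance more than $C/\kappa$ from $\R^2\setminus\M$ is matched. Here $C$ depends on $\Omega$ and $b_0$.
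\end{corol}
\begin{proof}
We follow Laczkovich \cite{La}. Tile the plane by squares of side $R/\kappa$. Let $U$ be a union of squares, and let $U'$ be obtained by adding the $p$ squares which touch $U$. Suppose that $U'\subset\M$. By \eqref{eq:law}, the numbers of points of $X_+$ and of $Y$ in $U$ differ by at most $CRp$. Also by \eqref{eq:law}, each added square contains at least $b_0R^2/2\pi-CR$ points of $X_+$, and the same holds for $\mathcal L$. For a large fixed $R$ we get
\[
\#(X_+\cap U)\leq\#(Y\cap U')\,,\qquad\#(Y\cap U)\leq\#(X_+\cap U')\,.
\]
Hall's theorem gives one matching covering the required points of $X_+$ and another covering those of $Y$. By the Mendelsohn-Dulmage theorem \cite{MD}, a single matching covers both sets.
\end{proof}

\subsection{The case of a vanishing field}
In the setting of \cite{HK1}, the superconducting layer contains two families of vortices with opposite total degrees.

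\begin{corol}
Let $n=2$, $|B_0|+|\nabla B_0|>0$ in $\overline\Omega$ and $\Gamma=\{B_0=0\}$. Let $t\in(0,1)$, and let $\omega\Subset\Omega$ be a smooth open set with $\partial\omega\cap\Gamma$ finite. Put $\omega_\pm=\{x\in\omega:0<\pm B_0(x)<t\kappa/H\}$. There is $\sigma_0>0$ such that, if $\kappa\ll H\leq\sigma_0\kappa^2$, stable critical points satisfy, as $\kappa\to\infty$,
\[
\mu(\omega_\pm)=\pm\frac{t^2\kappa^3}{4\pi H}\Big(\int_{\Gamma\cap\omega}\frac{ds}{|\nabla B_0|}+o(1)\Big)+O(\kappa)\,.
\]
\end{corol}
\begin{proof}
For $\sigma_0$ small and $\kappa$ large, $\omega_\pm\subset\M$ and $P_\kappa(\omega_\pm)$ is bounded. Apply \eqref{eq:law} and compute $\int_{\omega_\pm}B_0$ by the coarea formula.
\end{proof}

\section{The limiting problem}

\subsection{Notation}
For a smooth potential $a$, we write $D=\nabla-ia$ and $\beta=\curl a$. Points of $\R^3$ are written $y=(z,y_3)$, with $z=(y_1,y_2)\in\R^2\simeq\C$. When $n=2$, we omit $y_3$ and $D_3$, and identify the scalar $\beta$ with the vector $\beta_3e_3$. With $Z=D_1+iD_2$, we have
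\begin{equation}\label{eq:Z}
-D^2=Z^*Z+\beta_3-D_3^2\,.
\end{equation}
The potential $\Ab_0=\frac12(-y_2,y_1,0)$ generates the field $e_3$.

If $|D^2u|\leq|u|$ in $\B_1$ and $\|\beta\|_{L^6(\B_1)}\leq K$, then
\begin{equation}\label{eq:ell}
\sup_{\B_{1/2}}\big(|u|+|Du|\big)\leq C_K\|u\|_{L^2(\B_1)}\,,
\end{equation}
where $D^2=\sum_jD_j^2$. Indeed, in the Coulomb gauge of $\B_1$, $a$ is divergence free and bounded in $W^{1,6}\subset L^\infty$, so the interior $W^{2,p}$ estimates apply.

\subsection{Entire stable solutions}
For $0\leq b<1$, take $a=b\Ab_0$. Let $\mathcal S_b$ be the set of solutions of $-D^2v=(1-|v|^2)v$ in $\R^n$ such that $|v|\leq1$ and
\[
\Q(\phi):=\int_{\R^n}\Big(|D\phi|^2-(1-|v|^2)|\phi|^2+2(\re\bar v\phi)^2\Big)dy\geq0
\]
for all $\phi\in C_c^\infty$. By density, $\Q\geq0$ whenever $\|\phi\|^2:=\int(|D\phi|^2+|\phi|^2)$ is finite.

The set $\mathcal S_b$ is compact in $C^\infty_{\rm loc}$ and invariant under the magnetic translations $v\mapsto e^{-ib\Ab_0(m)\cdot y}v(y+m)$. It does not contain $0$, because the spectrum of $-D^2$ starts at $b<1$. Its elements are real analytic, so their zero sets have measure zero.

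\begin{thm}\label{thm:conn}
If $v\in\mathcal S_b$, then $\{v\neq0\}$ is connected.
\end{thm}
\begin{proof}
Suppose that $\{v\neq0\}$ is the disjoint union of non-empty open sets $O_+$ and $O_-$. The functions $v_\pm=v\mathbf 1_{O_\pm}$ are locally Lipschitz, and $Dv_\pm=\mathbf 1_{O_\pm}Dv$ is bounded by \eqref{eq:ell}. Put
\[
T=(-D^2-1+|v|^2)v_+=-(-D^2-1+|v|^2)v_-\,.
\]
Let $\chi(y)=\exp(-\sigma\sum_j|y_j|)$ with $0<\sigma<\frac12$, and let $\nu(E)=\sum_{m\in E}\chi(m)^2$ for $E\subset\Z^n$. The constants below do not depend on $\sigma$.

{\bf Step 1.} {\it Use of stability.} Testing the equation of $v$ against $\chi^2v_\pm$ gives
\begin{equation}\label{eq:IMS}
\Q(i\chi v_\pm)=\int\Big(|D(\chi v_\pm)|^2-(1-|v|^2)|\chi v_\pm|^2\Big)=\int|\nabla\chi|^2|v_\pm|^2\leq n\sigma^2\|\chi v_\pm\|_2^2\,.
\end{equation}
In particular $\|\chi Dv_\pm\|_2\leq C\|\chi v_\pm\|_2$. For $\zeta$ Lipschitz with compact support, the real bilinear form of $\Q$ satisfies
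\[
\Q(i\chi v_\pm,i\zeta)=\pm\re\langle T,\chi\zeta\rangle+\re\int\nabla\chi\cdot\big(v_\pm\overline{D\zeta}-\bar\zeta\,Dv_\pm\big)\,.
\]
The Cauchy-Schwarz inequality for the non-negative form $\Q$ therefore yields
\begin{equation}\label{eq:T}
|\re\langle T,\chi\zeta\rangle|\leq C\sigma\,\|\zeta\|\,\min_\pm\|\chi v_\pm\|_2\,.
\end{equation}

{\bf Step 2.} {\it An isoperimetric estimate.} Let $K_m=m+(0,1)^n$ for $m\in\Z^n$. By the Sobolev-Poincar\'e and H\"older inequalities, there is $t\in(0,\frac12)$ such that $\int_{K_m}f^2\leq\frac14\int_{K_m}|\nabla f|^2$ whenever $|\{f\neq0\}\cap K_m|<t$. The two sets $\mathcal N_\pm=\{m:|K_m\cap O_\pm|\geq t\}$ cover $\Z^n$. For $f=\chi|v_\pm|$, \eqref{eq:IMS} and the diamagnetic inequality give $\int|\nabla f|^2\leq2\int f^2$. So the cubes with $m\notin\mathcal N_\pm$ carry at most half of $\int f^2$, and
\[
0<\|\chi v_\pm\|_2^2\leq C\nu(\mathcal N_\pm)\,.
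\]

For a bounded function $f$ on $\Z$, telescoping gives
\[
\sum_ke^{-2\sigma|k|}|f(k)-f(0)|\leq C\sigma^{-1}\sum_ke^{-2\sigma|k|}|f(k+1)-f(k)|\,.
\]
We may replace $f(0)$ by the weighted mean of $f$ at the cost of a factor $2$. Averaging over one variable at a time, we obtain on $\Z^n$
\[
\|f-\bar f\|_{L^1(\nu)}\leq C\sigma^{-1}\sum_j\|f(\cdot+e_j)-f\|_{L^1(\nu)}\,,
\]
where $\bar f$ is the $\nu$-mean of $f$.

Let $\mathcal I$ be the set of $m$ such that $K_m'=m+(-1,2)^n$ meets each of $O_+$ and $O_-$ in measure at least $t$. It contains $\mathcal N_+\cap\mathcal N_-$, and both ends of every edge joining $\mathcal N_+$ to its complement. Taking $f=\mathbf 1_{\mathcal N_+}$, we find
\begin{equation}\label{eq:iso}
0<\min_\pm\|\chi v_\pm\|_2^2\leq C\min_\pm\nu(\mathcal N_\pm)\leq C\sigma^{-1}\nu(\mathcal I)\,.
\end{equation}

{\bf Step 3.} {\it A lower bound on $T$.} We claim that there is $c>0$ such that, for every $m\in\mathcal I$, some $\zeta_m\in C_c^\infty(K'_m)$ satisfies $\|\zeta_m\|\leq1$ and $\re\langle T,\zeta_m\rangle\geq c$.

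Otherwise, perform magnetic translations along a sequence in $\mathcal I$ for which the best such constant tends to $0$. Along a subsequence, the translates of $v$ converge to some $v^\infty\in\mathcal S_b$, and those of $v_\pm$ converge uniformly in $K_0'$ to functions $v_\pm^\infty$. These satisfy $v_+^\infty v_-^\infty=0$ and $(-D^2-1+|v^\infty|^2)v^\infty_\pm=0$ in $K_0'$. They are analytic, so one of them vanishes identically. But
\[
\int_{K_0'}|v_\pm^\infty|^2\geq\inf\Big\{\int_E|v^\infty|^2~:~E\subset K_0',\ |E|\geq t\Big\}>0\,.
\]
This proves the claim.

{\bf Step 4.} {\it Conclusion.} Apply \eqref{eq:T} to $\zeta=\chi^{-1}\sum_{m\in\mathcal J}\chi(m)^2\zeta_m$, with $\mathcal J\subset\mathcal I$ finite. We have $\|\zeta\|^2\leq C\nu(\mathcal J)$ and $\re\langle T,\chi\zeta\rangle\geq c\,\nu(\mathcal J)$. Letting $\mathcal J$ increase to $\mathcal I$ and using \eqref{eq:iso}, we get $\nu(\mathcal I)\leq C\sigma\nu(\mathcal I)$. Since $0<\nu(\mathcal I)<\infty$, this is false for small $\sigma$.
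\end{proof}

\subsection{The lowest Landau level}
Let $\mathcal F$ be the space of bounded functions of the form $f(z)e^{-|z|^2/4}$ with $f$ entire, endowed with the sup norm. These are the bounded solutions of $Zv=0$ in $\R^2$ for $a=\Ab_0$. Let $\Pi$ be the orthogonal projector onto the kernel of $Z$ in $L^2(\R^2)$. Its integral kernel has modulus $\frac1{2\pi}e^{-|z-z'|^2/4}$, and defines a bounded projection of $L^\infty$ onto $\mathcal F$ which commutes with the magnetic translations.

Near $H_{c_2}$, the order parameter varies slowly along the field lines. The next proposition will show that it cannot degenerate on a cross section.

\begin{prop}\label{prop:LLL}
Let $V\in C^2(\R;\mathcal F)$ be a bounded solution of
\begin{equation}\label{eq:LLL}
-V''=V-\Pi(|V|^2V)\,.
\end{equation}
Suppose that, for all $\phi\in H^1(\R;\Pi L^2)$,
\begin{equation}\label{eq:LLLst}
\Q_V(\phi):=\iint\Big(|\partial_t\phi|^2-(1-|V|^2)|\phi|^2+2(\re\overline V\phi)^2\Big)dz\,dt\geq0\,.
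\end{equation}
Then $V(0)$ is not the zero function.
\end{prop}
\begin{proof}
The derivatives $V'$ and $V''$ are bounded. Suppose that $V(0)=0$. Let $\chi\in C_c^\infty(\R^2;\R)$ equal $1$ on the unit disc, and let $\chi_R=\chi(\cdot/R)$ for $R\geq1$. Since $\|\nabla\chi_R\|_2$ does not depend on $R$, the decay of the kernel gives
\[
\|\Pi(\chi_Rf)-\chi_R\Pi f\|_2\leq C\|f\|_\infty\,.
\]
Put $V_R=\Pi(\chi_RV)$. In $L^2(\R^2)$, uniformly in $t$ and $R$, it follows that $V_R$ and $V_R'$ are $O(R)$, and that
\[
V_R'-\chi_RV'\,,\qquad\re(i\overline VV_R)\,,\qquad-V_R''-V_R+\Pi(|V|^2V_R)
\]
are $O(1)$.

Let $\xi\in C_c^\infty((-1,1);\R)$ equal $1$ on $[-\frac12,\frac12]$. For $\ell\geq2$, set
\[
\phi=i\,\xi(t/\ell)\,V_R(t)\,\mathbf 1_{t>0}\,,\qquad\zeta=i\,\xi(t)\,V_R'(0)\,.
\]
Both are admissible in \eqref{eq:LLLst}, since $V_R(0)=0$. Integrating by parts in $t$, we find
\[
\Q_V(\phi)\leq C(R^2/\ell+\ell R)\,,\qquad\Q_V(\zeta)\leq CR^2\,,\qquad\Q_V(\phi,\zeta)=-\|V_R'(0)\|_2^2+O(R)\,.
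\]
We use the Cauchy-Schwarz inequality for $\Q_V$, and let $R\to\infty$ and then $\ell\to\infty$. This gives $\int_{|z|<R}|V'(0)|^2dz=o(R^2)$. By averaging, there are points $z_k$ such that $\int_{|z-z_k|<k}|V'(0)|^2dz\to0$.

By Montel's theorem and the bounds on $V'$ and $V''$, a subsequence of the magnetic translates of $V$ by $z_k$ converges locally uniformly, together with the first $t$-derivatives. By dominated convergence, the limit $V_\infty$ satisfies \eqref{eq:LLLst} and the integrated form of \eqref{eq:LLL}, with $V_\infty(0)=V_\infty'(0)=0$. Gronwall's lemma in the sup norm gives $V_\infty=0$. But the zero function violates \eqref{eq:LLLst}.
\end{proof}

\subsection{Absence of common factors}
We call \emph{profile} either a positive multiple of an element of $\mathcal S_b$ with $0\leq b<1$, or a non-zero element of $\mathcal F$, regarded as a function on $\R^n$ independent of $y_3$. In both cases, a profile $v$ is real analytic, it satisfies $|\Delta v|\leq C(|\nabla v|+|v|)$ locally, and $\{v\neq0\}$ is dense and connected.

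\begin{prop}\label{prop:coprime}
If $v$ is a profile and $y_0\in\R^n$, then $\re v$ and $\im v$ are relatively prime in the ring $\C\{y-y_0\}$ of convergent power series.
\end{prop}
\begin{proof}
At each point of $\R^n$, let $g$ be a greatest common divisor of the germs of $\re v$ and $\im v$. The conjugate series $g^*$ is $g$ times a unit, so one of $g+g^*$ and $i(g-g^*)$ is again a greatest common divisor. Hence we may take $g$ real.

Relatively prime germs remain relatively prime at nearby points \cite[Ch.~0, Sec.~1]{GH}. So the local functions $g$ differ on overlaps by real analytic factors without zeros. Since $\R^n$ is simply connected, we can choose their signs so that all these factors are positive. The sign of $g$ is then well defined and locally constant on $\{v\neq0\}$. It is constant, because this set is connected.

Suppose that $g(y_0)=0$, and write $v=gw$ near $y_0$. The lowest order homogeneous parts at $y_0$ satisfy $v^0=g^0w^0$, and $v^0$ is harmonic. Following Brelot-Choquet \cite{BC}, we use that $v^0$ is orthogonal on the unit sphere to all polynomials of lower degree:
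\[
0=\int_{\mathbb S^{n-1}}v^0\,\overline{w^0}=\int_{\mathbb S^{n-1}}g^0|w^0|^2\,.
\]
Thus $g^0$ changes sign, and so does $g$ near $y_0$. Since $\{v\neq0\}$ is dense, this is a contradiction.
\end{proof}

\section{A priori estimates}

From now on $\kappa\geq1$, $(\psi,\Ab)$ is a critical point of \eqref{eq:GLf}, and
\[
h=\kappa H(\curl\Ab-B_0)\,,\qquad j=\im\big(\bar\psi\,(\nabla-i\kappa H\Ab)\psi\big)\,.
\]
We recall some standard facts \cite[Ch.~10]{FH-b}. The pair $(\psi,\Ab)$ is smooth in $\Omega$, $|\psi|\leq1$, and
\begin{equation}\label{eq:GL}
-(\nabla-i\kappa H\Ab)^2\psi=\kappa^2(1-|\psi|^2)\psi\quad\text{in }\Omega\,,\qquad\curl h=j\mathbf 1_\Omega\quad\text{in }\Omega_*\,,
\end{equation}
with the magnetic Neumann condition for $\psi$. If $n=2$, then $h\in H^1_0(\Omega)$ and $\curl h=(\partial_2h,-\partial_1h)$. If $n=3$, then $h\in L^2(\R^3)$ is divergence free.

The \emph{rescaling at} $x\in\Omega$ is $u(y)=\psi(x+y/\kappa)$, $a(y)=H\Ab(x+y/\kappa)$. It satisfies
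\begin{equation}\label{eq:resc}
\begin{gathered}
-D^2u=(1-|u|^2)u\,,\qquad\beta(y)=\Big(\frac H\kappa B_0+\frac h{\kappa^2}\Big)(x+y/\kappa)\,,\\
\curl\beta=\kappa^{-2}\im(\bar uDu)+H\kappa^{-2}(\curl B_0)(x+y/\kappa)\,.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:h}
If $\eps(x)\leq\frac1{16}$ and $b(x)\leq3$, then
\[
|h(x)|\leq C\kappa\int_\Omega\frac{|\psi(x')|^2}{|x-x'|^{n-1}}\,dx'\leq C\kappa\,.
\]
\end{lem}
\begin{proof}
The second equation in \eqref{eq:GL} gives $\|h\|_6\leq C\|j\|_2$ and, by the Biot-Savart formula,
\[
|h(x)|\leq C\int_\Omega|j(x')|\,|x-x'|^{1-n}dx'\,.
\]
Testing the first equation against $\psi$ gives $\|j\|_2\leq C\kappa$. Testing it against $\chi^2\psi$, with $\chi$ a cut-off function, gives for $r=1/(10\kappa)$ and every $x'$
\[
\int_{\Omega\cap\B(x',r)}|j|\leq C\kappa\int_{\Omega\cap\B(x',2r)}|\psi|^2\,.
\]
By a covering argument, this bounds the part of the Biot-Savart integral where $|x-x'|\geq1/(2\kappa)$ as required.

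For the rescaling at $x$, we have $\|\beta\|_{L^6(\B_1)}\leq C+C\kappa^{-1+n/6}\leq C$. Hence \eqref{eq:ell} gives $|j|\leq C\kappa^{n+1}\int_{\B(x,1/\kappa)}|\psi|^2$ in $\B(x,1/(2\kappa))$. This bounds the remaining part.
\end{proof}

\section{Upper bound and decay of the order parameter}

\subsection{A local bound}

\begin{prop}\label{prop:loc}
There is a universal constant $C$ with the following property. Let $L\geq1$, and let $u$ be a smooth solution of $-D^2u=(1-|u|^2)u$ in $\B_{4L}$ with $|u|\leq1$.
\begin{enumerate}
\item Suppose that $|\beta-be_3|+|\curl\beta|\leq L^{-2}$ for a constant $b\in[1-L^{-2},2]$. Then $|u(0)|\leq C/L$ and, if $n=3$,
\begin{equation}\label{eq:tube}
\int_{\{|z|<1,\ |y_3|<L/4\}}\big(|Zu|^2+|D_3u|^2\big)\,dy\leq CL^{-3}\,.
\end{equation}
\item Suppose that $n=2$, $1\leq\beta\leq3$ and $|\nabla\beta|\leq|u|\,|Du|$. Then $|u(0)|\leq Ce^{-L/C}$.
\end{enumerate}
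\end{prop}
\begin{proof}
By \eqref{eq:ell}, we may assume that $L\geq10$. Put $\theta=L^{-2}$ in case (1) and $\theta=0$ in case (2), so that $\beta_3\geq1-2\theta$. Let $q=Zu$ and $U(y)=\|u\|_{L^4(\B(y,1))}$. By \eqref{eq:ell}, $|u|+|Du|\leq CU\leq C$ in $\B_{3L}$.

{\bf Step 1.} {\it A cubic bound on $q$.} Commuting $Z$ with $D^2$ gives
\[
\big(-D^2+2\beta_3-1+|u|^2\big)q=-u\,(\partial_1+i\partial_2)|u|^2+O\big(|(\beta_1,\beta_2)|\,|D_3u|+|\curl\beta|\,|u|\big)\,.
\]
By Kato's inequality, $(-\Delta+\frac14)|q|\leq C(U^3+\theta U)$ in $\B_{3L}$. Let $G$ be the decaying fundamental solution of $-\Delta+\frac14$; it satisfies $\int G(y)e^{|y|/4}dy<\infty$. We apply the maximum principle, using $Ce^{-\sqrt3L/2}\sum_j\cosh(y_j/2)$ to dominate the boundary values. This gives
\begin{equation}\label{eq:q}
|q(y)|\leq C\int_{\B_{3L}}G(y-y')\,(U^3+\theta U)(y')\,dy'+Ce^{-L/3}\qquad(y\in\B_L)\,.
\end{equation}

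{\bf Step 2.} {\it A weighted estimate.} Let $w(y)=e^{-\sigma|z|}$ with $0<\sigma<\frac14$. Let $\eta\in C_c^\infty(\B_L;[0,1])$ satisfy $\eta=1$ in $\B_{L/2}$ and $|\nabla\eta|\leq C/L$. Set
\[
I=\int w\eta^4\big(|q|^2+|D_3u|^2+|u|^4\big)\,,\qquad
\mathfrak r=\begin{cases}L^{n-6}&\text{in case (1)},\\ e^{-\sigma L/8}&\text{in case (2)}.\end{cases}
\]
By \eqref{eq:Z}, $Z^*q-D_3^2u+|u|^2u=(1-\beta_3)u$. We test this against $w\eta^4u$, and apply Young's inequality to the terms containing $\theta$ or $\nabla\eta$. Since $w$ does not depend on $y_3$ and $\int_{\B_L}w\leq C_\sigma L^{n-2}$, we obtain
\begin{equation}\label{eq:I}
I\leq2\sigma\int w\eta^4|u||q|+C\int_{\B_L}w\,(\theta^2+|\nabla\eta|^4)\leq2\sigma\int w\eta^4|u||q|+C_\sigma\mathfrak r\,.
\end{equation}
By \eqref{eq:q} and Young's inequality,
\[
\int w\eta^4|u||q|\leq C\iint_{\B_L\times\B_{3L}}w(y)\eta(y)^4G(y-y')\big(|u(y)|^4+U(y')^4+\theta^2\big)dy\,dy'+C_\sigma\mathfrak r\,.
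\]
The terms $|u(y)|^4$ and $\theta^2$ contribute at most $CI+C_\sigma\mathfrak r$. For the term $U(y')^4=\int_{\B(y',1)}|u(y'')|^4dy''$, we use
\[
w(y)\eta(y)^4\leq8e^{|y-y''|/4}w(y'')\eta(y'')^4+8w(y)|\eta(y)-\eta(y'')|^4\,.
\]
The first part contributes at most $CI$. The second contributes at most $C_\sigma\mathfrak r$, as $|u|\leq1$. In case (1), this follows from $|\eta(y)-\eta(y'')|\leq C|y-y''|/L$. In case (2), it holds because $\eta(y)=\eta(y'')$ unless $|y|\geq L/4$ or $|y-y''|\geq L/4$.

Thus \eqref{eq:I} becomes $I\leq C\sigma I+C_\sigma\mathfrak r$, with $C$ independent of $\sigma$. Fixing $\sigma$ small, we get $I\leq C\mathfrak r$.

{\bf Step 3.} {\it Conclusion.} If $n=2$, then $|u(0)|\leq CU(0)\leq C\mathfrak r^{1/4}$, which proves both assertions. If $n=3$, we have obtained \eqref{eq:tube}. Moreover, by the diamagnetic inequality, $N(t)=\|u(\cdot,t)\|_{L^2(|z|<1)}$ satisfies
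\[
\int_{-L/4}^{L/4}\big(N^4+|N'|^2\big)dt\leq CL^{-3}\,.
\]
So the minimum and the oscillation of $N$ on this interval are both at most $C/L$. Now \eqref{eq:ell} gives $|u(0)|\leq C/L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dens}, assertions (1) and (2)}
Let $\tau=(1-b)_++\eps$. Fix $x$ with $b(x)\leq2$, let $K\geq64$, and put $L=(K\tau(x))^{-1/2}$. We want to prove
\begin{equation}\label{eq:K}
|\psi(x)|^2\leq CK\tau(x)\,,
\end{equation}
which is trivial if $L<1$.

Suppose that $L\geq1$. Then $4L/\kappa\leq d(x)/2$ and $\gamma L\leq\eps(x)$, so Lemma~\ref{lem:h} applies throughout $\B(x,4L/\kappa)$. By \eqref{eq:resc} and \eqref{eq:ell}, the rescaling at $x$ satisfies, in $\B_{4L}$,
\begin{equation}\label{eq:beta}
\Big|\beta-\frac H\kappa B_0(x)\Big|+|\curl\beta|\leq C\eps(x)+\kappa^{-2}|h(x+y/\kappa)|\,.
\end{equation}
After an orthogonal change of variables, Proposition~\ref{prop:loc}(1) yields \eqref{eq:K}, provided that $K$ exceeds a fixed constant and
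\begin{equation}\label{eq:hK}
\kappa^{-2}|h|\leq\tfrac12K\tau(x)\quad\text{in }\B(x,4L/\kappa)\,.
\end{equation}

If $B_0$ is not constant, Lemma~\ref{lem:h} gives $\kappa^{-2}|h|\leq C/\kappa\leq C\gamma\leq C\eps(x)$. So \eqref{eq:hK} holds with a fixed $K$.

If $B_0$ is constant, then so is $b$. Let $S=\sup_\Omega|\psi|^2/\tau$, which is finite. We insert
\[
|\psi|^2\leq S(1-b)_++\min\big(1,S(\kappa d)^{-2}\big)
\]
in Lemma~\ref{lem:h}, and split the integral at $|x-x'|=d(x)/2$. Since $\int_\Omega\min(1,S(\kappa d)^{-2})\leq C\sqrt S/\kappa$ and $d^{1-n}\leq Cd^{-2}$, we get
\[
\kappa^{-2}|h|\leq CS\kappa^{-1}\tau+C\sqrt S\,\eps\quad\text{wherever }\eps\leq\tfrac1{16}\,.
\]
Hence \eqref{eq:K} holds at every point with $K=C(1+\sqrt S+S/\kappa)$. It follows that $S\leq C(1+\sqrt S+S/\kappa)$, so $S\leq C$ for large $\kappa$.

This proves assertion (1). In both cases we have also shown that
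\begin{equation}\label{eq:hfinal}
\kappa^{-2}|h|\leq C\big(\kappa^{-1}(1-b)_++\eps\big)\quad\text{wherever }b\leq2\text{ and }\eps\leq\tfrac1{16}\,.
\end{equation}

For assertion (2), take $L=\kappa d(x)/8$. By \eqref{eq:hfinal}, $|\beta-H/\kappa|\leq C\eps(x)$ in $\B_{4L}$. So $1\leq\beta\leq3$ there if $M$ is large. By \eqref{eq:resc}, $|\nabla\beta|\leq|u||Du|$, and Proposition~\ref{prop:loc}(2) applies.\qed

\section{Blow-up and lower bound}

A sequence of stable critical points, with parameters $(\kappa_k,H_k)$ and marked points $x_k\in\Omega$, is called \emph{admissible} if
\[
\kappa_k\to\infty\,,\qquad\Lambda_k^2:=1-b(x_k)>0\,,\qquad\eps(x_k)/\Lambda_k^2\to0\,.
\]

\begin{prop}\label{prop:blow}
Let $(u_k,a_k)$ be the rescalings at $x_k$ of an admissible sequence. Up to a subsequence, orthogonal changes of variables and gauge transformations, $a_k$ converges in $C^\infty_{\rm loc}(\R^n)$ and $u_k/\Lambda_k$ converges in $C^\infty_{\rm loc}(\R^n)$ to a profile.
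\end{prop}
\begin{proof}
Write $\Lambda=\Lambda_k$ and $b_k=1-\Lambda^2$. We may assume that $\frac{H_k}{\kappa_k}B_0(x_k)=b_ke_3$ and $b_k\to b\in[0,1]$.

{\bf Step 1.} {\it Compactness.} We have $\kappa_kd(x_k)\Lambda\to\infty$ and $\gamma=o(\Lambda^3)$. Fix $R$. By Theorem~\ref{thm:dens}(1), \eqref{eq:hfinal}, \eqref{eq:ell} and \eqref{eq:resc}, we have for large $k$
\begin{equation}\label{eq:bu}
|u_k|+|Du_k|\leq C\Lambda\,,\qquad|\beta_k-b_ke_3|+|\curl\beta_k|=o(\Lambda^2)\quad\text{in }\B_{R/\Lambda}\,,
\end{equation}
with $C$ independent of $R$. The last term in \eqref{eq:resc} and each of its derivatives are $O(\gamma)$. An elliptic bootstrap in local Coulomb gauges then shows that $\beta_k$ is bounded in $C^\infty_{\rm loc}$. In the gauge $y\cdot a_k=0$, we get $a_k\to b\Ab_0$ and, along a subsequence, $u_k/\Lambda\to v$ in $C^\infty_{\rm loc}$.

If $b<1$, the equation and the stability pass to the limit, so $\sqrt{1-b}\,v\in\mathcal S_b$ and we are done.

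From now on $b=1$, so $\Lambda\to0$. If $n=2$, we regard $u_k$ as a function of three variables independent of $y_3$; it is still a stable solution. We apply \eqref{eq:tube} with $L=1/\Lambda$ at boundedly many centers and get
\begin{equation}\label{eq:tube2}
\int_{\{|z|<R,\ |y_3|<R/\Lambda\}}\big(|Zu_k|^2+|D_3u_k|^2\big)\,dy\leq C_R\Lambda^3\,.
\end{equation}
Hence $Zv=\partial_3v=0$, that is, $v\in\mathcal F$. It remains to show that $v\neq0$.

{\bf Step 2.} {\it The slow variable.} We dilate by the factor $\sqrt{b_k}\to1$, which does not change $v$, and keep the same notation. The field becomes $e_3+o(\Lambda^2)$ and the equation becomes
\[
-D^2u_k=b_k^{-1}(1-|u_k|^2)u_k\,,\qquad b_k^{-1}=1+\Lambda^2+o(\Lambda^2)\,.
\]
The homotopy formula for the retraction $(z,y_3)\mapsto(sz,y_3)$ provides a gauge in which
\begin{equation}\label{eq:gauge}
|a_k-\Ab_0|\leq o(\Lambda^2)\,|z|\quad\text{in }\B_{R/\Lambda}\,,\text{ for every }R\,.
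\end{equation}
In this gauge, put $V_k(z,t)=\Lambda^{-1}u_k(z,t/\Lambda)$. By \eqref{eq:bu}, $V_k$ is bounded and locally uniformly Lipschitz in $z$. By \eqref{eq:tube2}, $\partial_tV_k$ is bounded and $ZV_k\to0$ in $L^2_{\rm loc}$. So the sequence is locally equicontinuous. A subsequence converges locally uniformly to a bounded function $V$, with $V(\cdot,t)\in\mathcal F$ for all $t$ and $|V(\cdot,0)|=|v|$.

{\bf Step 3.} {\it The limit equation.} Let $\phi(z,t)$ be a finite sum of functions $\xi(t)z^me^{-|z|^2/4}$ with $\xi\in C_c^\infty(\R;\C)$. Put $\phi_k(y)=\phi(z,\Lambda y_3)\chi(\Lambda z)$, where $\chi\in C_c^\infty(\R^2)$ equals $1$ near $0$. The cut-off produces only exponentially small errors. So \eqref{eq:Z} and \eqref{eq:gauge} give, both for $f=u_k/\Lambda$ and for $f=\phi_k$,
\[
\int Df\cdot\overline{D\phi_k}\,dy=\int f\,\overline{\big(\phi-\Lambda^2\partial_t^2\phi\big)_k}\,dy+o(\Lambda)\,.
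\]
We insert the first choice in the equation of $u_k$ and the second in the stability inequality. Since $dy=\Lambda^{-1}dz\,dt$, dividing by $\Lambda$ and letting $k\to\infty$ gives
\[
-\iint V\,\overline{\partial_t^2\phi}=\iint(1-|V|^2)V\bar\phi\,,\qquad\Q_V(\phi)\geq0\,.
\]
An element of $\mathcal F$ is determined by its pairings with the functions $z^me^{-|z|^2/4}$, so $V$ solves \eqref{eq:LLL} weakly. The right side of \eqref{eq:LLL} is bounded. Thus $V$ is Lipschitz with values in $\mathcal F$, and then of class $C^2$. By density, \eqref{eq:LLLst} holds. Proposition~\ref{prop:LLL} gives $v\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dens}, assertion (3)]
If the assertion fails for $M=C=\kappa_0=k$ and every $k$, we get an admissible sequence with $\int_{\B_1}|u_k/\Lambda_k|^2\to0$. The profile given by Proposition~\ref{prop:blow} then vanishes in $\B_1$. This is impossible, since it is analytic and non-zero.
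\end{proof}

\section{Local vorticity estimates}

The next lemma is a version of the multiplicity argument of \cite{HHL,HHHN}. We include a proof.

\begin{lem}\label{lem:mult}
Let $m\in\{1,2\}$ and let $G_k\to F$ in $C^\infty_{\rm loc}(\R^n;\R^m)$, with $F$ real analytic. If $m=1$, suppose that $F\not\equiv0$. If $m=2$, suppose that $F_1$ and $F_2$ are relatively prime in $\C\{y-y_0\}$ for every $y_0\in\R^n$.

Then, for every point, there are a neighborhood $U$, linear coordinates and an integer $N$ such that, for large $k$, each affine coordinate $m$-plane contains at most $N$ zeros of $G_k$ in $U$. Moreover,
\begin{equation}\label{eq:area}
\limsup_{k\to\infty}\mathcal H^{n-m}\big(\{y\in\B_2:G_k(y)=0,\ \operatorname{rank}dG_k(y)=m\}\big)<\infty\,.
\end{equation}
\end{lem}
\begin{proof}
We may assume that the point is $0$ and that $F(0)=0$. We choose real linear coordinates such that, on each complexified coordinate $m$-plane through $0$, the origin is an isolated zero of $F$. If $m=1$, we take axes on which $F$ does not vanish identically. If $m=n=2$, there is nothing to do. If $m=2$ and $n=3$, the complex zero set is a germ of curve, and we take three independent real linear forms none of which vanishes identically on one of its finitely many branches.

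Let $P\simeq\R^m$ be one of these planes. By the Nullstellensatz, the quotient of the ring of convergent power series on $P$ by the ideal $(F_1|_P,\dots,F_m|_P)$ has finite dimension $N$. Hence the distributions on $P$ which are supported at $0$ and annihilated by all the $F_i$ form a space of dimension at most $N$.

Suppose that the conclusion fails for the planes parallel to $P$. Along a subsequence, there are then $c_k\to0$ and distinct zeros $p_0,\dots,p_N\in P$ of $G_k(c_k+\cdot)$, all tending to $0$. Let $E_k$ be the span of the Dirac masses at these points. For a smooth $f$, the Kergin polynomial \cite{MM}
\[
\sum_{r=0}^N\int_{\Sigma_r}d^rf\Big(\sum_{i=0}^rs_ip_i\Big)(y-p_0,\dots,y-p_{r-1})\,ds
\]
agrees with $f$ at $p_0,\dots,p_N$; here $\Sigma_r$ is the standard $r$-simplex, of volume $1/r!$. Its coefficients are bounded by $C\|f\|_{C^N(\B_1)}$. Consequently, for $T\in E_k$,
\[
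|T(f)|\leq C\,|T|\,\|f\|_{C^N(\B_1)}\,,\qquad\text{where }|T|^2=\sum_{|\alpha|\leq N}|T(y^\alpha)|^2\,.
\]
Take a basis of $E_k$ which is orthonormal for $|\cdot|$. Along a subsequence, it converges to $N+1$ orthonormal distributions supported at $0$. They are annihilated by the $F_i$, because $G_k(c_k+\cdot)\to F$ in $C^N$. This contradiction proves the first assertion.

For \eqref{eq:area}, cover $\overline{\B_2}$ by finitely many such neighborhoods. In each of them, apply the area formula to the projections along the coordinate $m$-planes.
\end{proof}

Where $\psi\neq0$, we define the gauge invariant phase gradient
\[
\pb=\im\frac{\nabla\psi}\psi-\kappa H\Ab\,.
\]

\begin{prop}\label{prop:vort}
There exist positive constants $M$, $C$ and $\kappa_0$ such that, if $\kappa\geq\kappa_0$, $(\psi,\Ab)$ is stable and $x\in\M$, then $\psi/|\psi|\in W^{1,1}(\B(x,2/\kappa))$ and
\begin{equation}\label{eq:vort}
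\kappa\int_{\B(x,2/\kappa)}|\pb|+|\mu|\big(\B(x,2/\kappa)\big)\leq C\kappa^{2-n}\,.
\end{equation}
If $n=2$, this ball contains at most $C$ zeros of $\psi$.
\end{prop}
\begin{proof}
Arguing by contradiction with $M=C=\kappa_0=k$, it suffices to prove these assertions, with some constant, along a subsequence of any admissible sequence. Let $v_k=u_k/\Lambda_k\to v$ be as in Proposition~\ref{prop:blow}. If $v$ is a constant multiple of a real function, we perform the further gauge transformation which multiplies $v_k$ and $v$ by $e^{iy_1}$. Then $\im(e^{-i\vartheta}v)\not\equiv0$ for every $\vartheta\in\R$. The ideal generated by $\re v$ and $\im v$ is unchanged, so they are relatively prime by Proposition~\ref{prop:coprime}.

{\bf Step 1.} {\it The zeros.} Apply Lemma~\ref{lem:mult} with $m=2$ and $G_k=v_k$. If $n=2$, the number of zeros of $v_k$ in $\B_2$ is bounded for large $k$. In both dimensions, locally and in suitable coordinates, almost every coordinate line misses the zero set of $v_k$.

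{\bf Step 2.} {\it The phase.} The coarea formula on $\{v_k\neq0\}$ gives
\[
\int_{\B_2}\Big|\im\frac{\nabla v_k}{v_k}\Big|\,dy=\int_0^{2\pi}\mathcal H^{n-1}\big(\{y\in\B_2:v_k/|v_k|=e^{i\vartheta}\}\big)\,d\vartheta\,.
\]
Suppose that the left side is not bounded for large $k$. By Sard's theorem, along a subsequence there are regular values $\vartheta_k\to\vartheta$ for which the measure of the level set tends to infinity. This contradicts \eqref{eq:area} for $m=1$ and $G_k=\im(e^{-i\vartheta_k}v_k)$.

Together with Step 1, this shows that $v_k/|v_k|\in W^{1,1}(\B_2)$. Since $a_k$ is bounded in $\B_2$, scaling back gives the bound on $\pb$.

{\bf Step 3.} {\it The mass.} Let $\mu_k$ be the vorticity of $v_k$. By dominated convergence, it is the distributional limit, as $s\to0$, of
\[
\mu_{k,s}=\frac1{2\pi}\curl\frac{\im(\bar v_k\nabla v_k)}{|v_k|^2+s^2}=\frac{s^2\,\nabla\re v_k\times\nabla\im v_k}{\pi(|v_k|^2+s^2)^2}\,.
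\]
By the coarea formula,
\[
\int_{\B_2}|\mu_{k,s}|=\int_\C\frac{s^2}{\pi(|\zeta|^2+s^2)^2}\,\mathcal H^{n-2}\big(\{v_k=\zeta\}\cap\B_2\big)\,d\zeta\,.
\]
The weight has integral $1$, and the contribution of $|\zeta|\geq1/k$ tends to $0$ with $s$. Hence
\[
|\mu_k|(\B_2)\leq\operatorname*{ess\,sup}_{|\zeta|<1/k}\mathcal H^{n-2}\big(\{v_k=\zeta\}\cap\B_2\big)\,.
\]
The right side is bounded for large $k$, by \eqref{eq:area} applied to $G_k=v_k-\zeta_k$ with arbitrary regular values $|\zeta_k|<1/k$. Scaling back completes the proof of \eqref{eq:vort}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

{\bf Step 1.} {\it Structure of the vortices.} Assertion (1) is Proposition~\ref{prop:vort}, except for the rectifiability when $n=3$. This follows from a theorem of Jerrard-Soner \cite{JS}: if a map in $W^{1,1}$ takes values in $\mathbb S^1$ and its vorticity \eqref{eq:mu} is a finite measure, then the vorticity is a rectifiable current of codimension two with integer multiplicity.

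{\bf Step 2.} {\it Distribution of the vortices.} We take $M$ so large that $b\leq2$ and $\eps\leq\frac1{16}$ in every ball $\B(x,2/\kappa)$ with $x\in\M$. In the union of these balls, \eqref{eq:mu} and Lemma~\ref{lem:h} give
\begin{equation}\label{eq:id}
2\pi\mu-\kappa HB_0=\curl\pb+h\,,\qquad|h|\leq C\kappa\,,\qquad\kappa H|B_0|\leq2\kappa^2\,.
\end{equation}

Let $\omega\subset\M$ be a Borel set. Let $f$ be the convolution of $\mathbf 1_\omega$ with a standard mollifier of radius $1/(2\kappa)$. Then $0\leq f\leq1$ and $|\nabla f|\leq C\kappa$, and both $f-\mathbf 1_\omega$ and $\nabla f$ vanish outside
\[
\Sigma=\{x:\dist(x,\partial\omega)\leq1/(2\kappa)\}\,.
\]
By the Poincar\'e inequality, $\int f\leq C\int|\nabla f|\leq CP_\kappa(\omega)$.

A maximal $1/\kappa$-separated subset of $\partial\omega$ has at most $C\kappa^{n-1}P_\kappa(\omega)$ points. Replacing each by a nearby point of $\omega$, we cover $\Sigma$ by that many balls $\B(x,2/\kappa)$ with $x\in\M$. We test \eqref{eq:id} against $f$ and apply \eqref{eq:vort} in each of these balls. This yields
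\[
\Big|2\pi\mu(\omega)-\kappa H\int_\omega B_0\Big|\leq2\pi|\mu|(\Sigma)+2\kappa^2|\Sigma|+C\kappa\int_\Sigma|\pb|+C\kappa\int f\leq C\kappa P_\kappa(\omega)\,,
\]
which is \eqref{eq:law}.\qed

\end{document}
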